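\documentclass[reqno,11pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Theorem}[equation]{Theorem}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem{Remark}[equation]{Remark}

\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\N{\mathbb N}
\newcommand\T{\mathbb T}
\newcommand\OO{\mathcal O}
\newcommand\Phat{\widehat{\mathcal P}}
\newcommand\Lhat{\widehat L}
\newcommand\Uhat{\widehat U}
\newcommand\Xhat{\widehat X}
\newcommand\chat{\hat c}
\newcommand\lamhat{\widehat\lambda}
\newcommand\eps{\varepsilon}
\newcommand\Li{\operatorname{Li}}
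\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\diag{\operatorname{diag}}
\newcommand\vol{\operatorname{vol}}
\renewcommand\Re{\operatorname{Re}}

\begin{document}

\title{Extended Aomoto Polylogarithms\\and All Cheeger-Chern-Simons Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all $1\le k\le n$, we express the Cheeger-Chern-Simons class $\chat_k$ of flat complex vector bundles of rank~$n$ by a finite sum of polylogarithms per simplex. The formula holds in $\C/(2\pi i)^k\Z$, so no torsion is lost. This extends the theorem of Goette and Zickert for $k=n=2$ to every degree and rank. It also gives polylogarithmic \v Cech cocycles for all integral Chern classes.
\end{abstract}

\maketitle

\section*{Introduction}

Cheeger and Simons~\cite{CS} attach to a flat complex vector bundle of rank~$n$ classes~$\chat_k$ of degree $2k-1$ with coefficients in $\C/\Z(k)$, where $1\le k\le n$ and $\Z(k)=(2\pi i)^k\Z$. The universal class amounts to a homomorphism
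$$\chat_k\colon H_{2k-1}(GL(n,\C^\delta))\longrightarrow\C/\Z(k)\;,$$
where $\delta$ indicates the discrete topology. Its reduction modulo $\R(k)$ gives the Borel regulator. Up to sign, $\chat_1$ is the logarithm of the determinant. One would like an equally concrete description for all~$k$, by a finite sum of polylogarithms attached to each simplex of a cycle.

For $k=2$, Dupont~\cite{Du1} found such a formula modulo~$\Q(2)$. Neumann~\cite{N} introduced \emph{flattenings}, which are coherent choices of logarithms, and evaluated the dilogarithm on flattened simplices. His method was adapted to $SL(2,\C)$ in~\cite{DZ}, and Goette and Zickert~\cite[Theorem~4.1]{GZ} obtained the full class in the form $\chat_2=\Lhat\circ\lamhat$. This was carried over to $SL(n,\C)$ in~\cite{GTZ} and to $K_3$ of number fields in~\cite{Z1}.

Less is known for $k\ge3$. Modulo $\R(k)$ there are formulas in terms of single valued Grassmannian polylogarithms, see~\cite{HY}, \cite{G3}. Kupers, Rudenko and Sierra~\cite{KRS} prove that multiple polylogarithms span the framed mixed Tate motives over a number field, with rational coefficients. Goncharov~\cite{G4} gives local polylogarithmic formulas for the Chern classes in rational Deligne cohomology for $k\le4$, and leaves $k>4$ open. Zickert~\cite{Z2} uses a holomorphic trilogarithm to define an invariant of $H_5(SL(3,\C^\delta))$ modulo $\frac12\Z(3)$, and speculates that twice this invariant is~$\chat_3$. For $k=n$, Kerr, Lewis and Lopatto~\cite{KLL} propose a candidate cocycle given by the integral of a current; see~\cite{Li} for an integral version of the Abel-Jacobi map on higher Chow groups. There are also cocycles that integrate a transgression form over auxiliary chains, see~\cite{CS}, \cite{BM}. We know of no earlier polylogarithmic formula that is proved to give the full class for any $k\ge3$.

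In this paper we prove such a formula for all $k$ and~$n$. We construct a holomorphic function~$\Lhat_k$ with values in $\C/\Z(k)$ on a space of flattened $(k+1)\times(k+1)$-matrices, and a map~$\lamhat$ that assigns $\binom nk^2$ flattened matrices to each simplex. Theorem~\ref{MainThm} states that
$$\chat_k=\eps_k\,\Lhat_k\circ\lamhat\qquad\text{on }H_{2k-1}(GL(n,\C^\delta))\;,\qquad\text{where }\eps_k=-(-1)^{k(k-1)/2}\;.$$
For $n=k$ there is a single term. Choose a generic covector~$A_p$, vector~$B_p$ and number~$C_p$ at each vertex~$p$, and put $a_{pq}=A_pg_{pq}B_q$, where $g_{pq}$ is parallel transport. Then the simplex $(0,\dots,2k-1)$ contributes
$$\eps_k\,\Lhat_k\begin{pmatrix}C_{k-1}&\cdots&C_{2k-1}\\a_{0,k-1}&\cdots&a_{0,2k-1}\\\vdots&&\vdots\\a_{k-1,k-1}&\cdots&a_{k-1,2k-1}\end{pmatrix}\;.$$
The function $\Lhat_k$ is an explicit finite sum of multiple polylogarithms, and flattenings are obtained by free choices of branches in lower weights. As a consequence, we get polylogarithmic \v Cech cocycles for all topological Chern classes, as asked for in~\cite[Section~1.1]{G4}, with integral coefficients.

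The function underlying $\Lhat_k$ is Aomoto's polylogarithm. Its additivity and its differential equation are classical, see~\cite{A}, \cite{BGSV}, and a link with $K$-theory was proposed in~\cite{BMS}. The passage from rank~$k$ to rank~$n$ by sums over partial flags is modelled on~\cite{G1} and~\cite{GTZ}. The main new points are the cocycle itself and the description of all flattenings in Proposition~\ref{FreeProp}. The proof in~\cite{GZ} uses that $H_3(SL(2,\C^\delta))$ is divisible. We use instead that a holomorphic class is determined by its restrictions to finite subgroups.

Section~\ref{AomotoSect} introduces~$\Lhat_k$. In Section~\ref{RelSect} we derive its functional equations and classify flattenings. Section~\ref{BlochSect} constructs~$\lamhat$, and Section~\ref{CCSSect} contains the proof of the main theorem. Bundles that are not flat are treated in Section~\ref{ChernSect}.

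\begin{rem}
We normalise $\chat_k$ by $\chat_k(\partial\Gamma)=(2\pi i)^k\int_\Gamma c_k(\nabla)$, where $c_k(\nabla)$ is the Chern form with integral periods. For a flat bundle, the Bockstein of $\chat_k$ is then $-(2\pi i)^kc_k$. We write $G=GL(n,\C)$. An $m$-simplex of the nerve~$NG$ is a family $g=(g_{pq})_{0\le p,q\le m}$ in~$G$ with $g_{pq}g_{qq'}=g_{pq'}$, and $g_{pq}$ maps the fibre at~$q$ to the fibre at~$p$. Simplicial objects are taken without degeneracies.
\end{rem}

\section{The Extended Aomoto Polylogarithm}\label{AomotoSect}

For nowhere vanishing functions $z_0,\dots,z_j$, put
$$\omega(z_0,\dots,z_j)=d\log\frac{z_1}{z_0}\wedge\dots\wedge d\log\frac{z_j}{z_0}
=\sum_{q=0}^j(-1)^q\bigwedge_{q'\ne q}d\log z_{q'}\;.$$
The second expression shows that
\begin{equation}\label{AddEq}
\sum_{q=0}^{j+1}(-1)^q\,\omega(z_0,\dots,\widehat{z_q},\dots,z_{j+1})=0\;.
\end{equation}

Call a complex matrix \emph{positive} if all its entries have positive real part. For a positive matrix $a=(a_{pq})_{0\le p,q\le j}$, consider the functions $l_q=\sum_p\tau_pa_{pq}$ of the barycentric coordinates on the standard simplex~$\Delta^j$. The \emph{Aomoto polylogarithm} of weight~$j$ is
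\begin{equation}\label{LDef}
L_j(a)=\int_{\Delta^j}\omega(l_0,\dots,l_j)=\det a\int_{\Delta^j}\frac{d\tau_1\cdots d\tau_j}{l_0\cdots l_j}\;.
\end{equation}
Thus $L_0=1$ and $L_1(a)=\log\frac{a_{00}a_{11}}{a_{01}a_{10}}$. Inserting Feynman's formula
$$\frac1{l_0\cdots l_j}=j!\int_{\Delta^j}\frac{d\tau'_1\cdots d\tau'_j}{(\tau'_0l_0+\dots+\tau'_jl_j)^{j+1}}\;,$$
we see that $L_j$ is invariant under transposition.

Let $U_j$ be the connected manifold of $(j+1)\times(j+1)$-matrices whose minors of size at most~$j$ are all nonzero. It contains singular matrices, namely the generic ones of rank~$j$. We write $a_{IJ}$ for the submatrix with rows~$I$ and columns~$J$, and $a^{pq}$ for the one obtained by deleting row~$p$ and column~$q$.

\begin{Lemma}\label{AomotoLemma}
Let $j\ge1$. On positive matrices in~$U_j$, we have
\begin{equation}\label{ODE}
dL_j(a)=\sum_{p,q}(-1)^{p+q}\,L_{j-1}(a^{pq})\,d\log\det a^{pq}\;.
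\end{equation}
The function $L_j$ continues analytically along every path in~$U_j$ that starts at a positive matrix. If the path ends at a singular matrix, the value obtained there lies in~$\Z(j)$.
\end{Lemma}

\begin{proof}
Consider the form $\omega=\omega(z_0,\dots,z_j)$ on the torus $\T=(\C^\times)^{j+1}/\C^\times\subset\C P^j$. For $a\in U_j$ and $\emptyset\ne I\subsetneq\{0,\dots,j\}$, let $Y_I(a)$ be the intersection of~$\T$ with the projective span of the rows in~$I$. Call a smooth simplex $\gamma\colon\Delta^j\to\T$ \emph{adapted} to~$a$ if it maps each proper face~$I$ into~$Y_I(a)$. For positive~$a$, the simplex $(l_0:\dots:l_j)$ is adapted. Each $Y_I(a)$ is the complement of $j+1$ hyperplanes in general position in $\C P^{|I|-1}$, so these spaces form a smooth fibre bundle over~$U_j$. By applying the homotopy lifting property to one face after another, we can deform an adapted simplex smoothly along any smooth path in~$U_j$.

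By Stokes' theorem, the derivative of $\int_\gamma\omega$ in such a family is $\sum_p(-1)^p\int_{\partial_p\gamma}\iota_{\dot\gamma}\omega$. The face $\partial_p\gamma$ lies in the hyperplane $\sum_qc_qz_q=0$, where $c_q=(-1)^q\det a^{pq}$. Along this face, the vector field
$$\dot\gamma+\sum_q\frac{\dot c_q}{c_q}\,z_q\frac\partial{\partial z_q}$$
is tangent to the hyperplane, on which $\omega$ vanishes for dimension reasons. The contraction of~$\omega$ with $z_q\,\partial/\partial z_q$ is $-(-1)^q\omega(z_0,\dots,\widehat{z_q},\dots,z_j)$. Hence the derivative equals
$$\sum_{p,q}(-1)^{p+q}\,(\log\det a^{pq})^{\textstyle\cdot}\int_{\partial_p\gamma}\omega(z_0,\dots,\widehat{z_q},\dots,z_j)\;.$$
This proves~\eqref{ODE}. If we forget the coordinate~$z_q$, then $\partial_p\gamma$ becomes adapted to $a^{pq}\in U_{j-1}$. By induction on~$j$, it follows that $L_j$ continues along the path, and that the continuation is~$\int_\gamma\omega$.

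If $a$ is singular, all its rows lie in one hyperplane. The intersection~$Y$ of this hyperplane with~$\T$ contains~$\partial\gamma$. The integral homology of a hyperplane complement is free, and its integral cohomology ring is generated by the logarithmic classes of degree one~\cite{Br}. Therefore $H_{j-1}(Y)\to H_{j-1}(\T)$ is injective, and $\partial\gamma=\partial\gamma'$ for an integral chain~$\gamma'$ in~$Y$. Since $\omega|_Y=0$, the number $\int_\gamma\omega=\int_{\gamma-\gamma'}\omega$ is a period of~$\omega$ on~$\T$, so it lies in~$\Z(j)$.
\end{proof}

\begin{Definition}\label{FlatDef}
A \emph{flattening} of $a\in U_j$ is a family $\ell=(\ell_{IJ})_{1\le|I|=|J|\le j}$ of values of the functions $L_{|I|-1}(a_{IJ})$, all obtained by continuation along the same path in~$U_j$ from a positive matrix to~$a$. We denote the set of flattened matrices by~$\Uhat_j$.
\end{Definition}

By~\eqref{ODE}, the values $\ell_{IJ}$ determine the germs of these functions, so $\Uhat_j$ is a covering space of~$U_j$. For $j=2$, a flattening consists of logarithms of cross-ratios, as in~\cite{N}.

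\begin{Proposition}\label{LhatProp}
For $j\ge1$, analytic continuation of $L_j$ defines a holomorphic function $\Lhat_j\colon\Uhat_j\to\C/\Z(j)$ that vanishes over the singular matrices. For every path~$c$ in~$U_j$ from~$a$ to a singular matrix,
\begin{equation}\label{LhatEq}
\Lhat_j(a,\ell)=-\sum_{m=1}^j\ \sum_{I_\bullet,J_\bullet}\pm\,\ell_{I_mJ_m}\int_cd\log\det a_{I_mJ_m}\circ\dots\circ d\log\det a_{I_1J_1}\;.
\end{equation}
Here $I_\bullet$ and $J_\bullet$ run over the chains that start with $I_0=J_0=\{0,\dots,j\}$ and lose one element in each of $m$ steps. Each deletion contributes the sign $(-1)^p$, where $p\ge0$ is the current position of the deleted element. The leftmost form is integrated first.
\end{Proposition}

\begin{proof}
Continue $L_j$ along any path that defines~$\ell$, and then along~$c$. The final value lies in~$\Z(j)$ by Lemma~\ref{AomotoLemma}. Repeated integration of~\eqref{ODE} along~$c$ shows that the value at~$a$ is congruent to the right hand side of~\eqref{LhatEq}, which involves the first path only through~$\ell$.
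\end{proof}

\begin{Remark}\label{MPLRem}
Let $a$ be invertible. Choose a generic column~$u$ and row~$v$ with $va^{-1}u=1$, and take~$c$ in the complex line $a-\tau uv$, from $\tau=0$ to $\tau=1$. On this line the proper minors are
$$(1-\tau z_{IJ})\det a_{IJ}\;,\qquad\text{where }z_{IJ}=v_J(a_{IJ})^{-1}u_I\ne0,1\;.$$
With $z_i=z_{I_iJ_i}$, the iterated integral in~\eqref{LhatEq} is therefore the multiple polylogarithm
$$(-1)^m\Li_{1,\dots,1}\Bigl(\frac{z_m}{z_{m-1}},\dots,\frac{z_2}{z_1},z_1\Bigr)\;.$$
Any path from $0$ to~$1$ that avoids the poles may be used, provided it is the same in all terms.
\end{Remark}

\section{Relations and Flattenings}\label{RelSect}

From now on we fix $1\le k\le n$ and put $b=n-k$ and $r=b+1$. Let $V$ be a finite ordered set with least element~$*$. A \emph{block matrix} on~$V$ is a square matrix~$a$ indexed by $V\times\{1,\dots,r\}$, in lexicographic order. It is \emph{generic} if all its minors of size at most~$n$ are nonzero, and \emph{totally positive} if all its minors are positive real numbers.

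Let $s,t\in\N^V$ have entries between $0$ and~$r$ and equal sums $|s|=|t|$. We write $D_{s,t}$ for the minor formed by the first $s_p$ rows and the first $t_p$ columns belonging to each $p\in V$. Let $e_p\in\N^V$ be the unit vectors, and $e_I=\sum_{p\in I}e_p$.

To keep track of the relations, we use the algebra $Q=\Z[x_p:p\in V]\otimes\Lambda[\theta_p:p\in V]$ with the anticommuting differentials
$$\partial=\sum_p\frac\partial{\partial\theta_p}\qquad\text{and}\qquad\partial'=\sum_px_p\frac\partial{\partial\theta_p}\;.$$
Write $\theta_I$ for the product of the $\theta_p$ with $p\in I$ in increasing order. The \emph{multidegree} of the monomial $x^s\theta_I$ is $s+e_I$. Let $Q_j$ be spanned by the monomials with $|s|=b$ and $|I|=j+1$, and let $S_j=S_j(V)$ be the image of $Q_j$ in $Q/(\partial Q+\partial'Q)$.

To monomials $\mu=x^s\theta_I$ and $\nu=x^t\theta_J$ in~$Q_j$, we attach the matrix
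$$a(\mu,\nu)=\bigl(D_{s+e_p,\,t+e_q}\bigr)_{p\in I,\,q\in J}\;.$$
Sylvester's identity says that
\begin{equation}\label{Sylvester}
\det a(\mu,\nu)=D_{s,t}^{\,j}\,D_{s+e_I,\,t+e_J}\;.
\end{equation}
Applying it to submatrices, we see that $a(\mu,\nu)\in U_j$ if $a$ is generic and $j\le k$. For $a$ close to a totally positive matrix, we define a bilinear form $f_j$ on~$Q_j$ by $f_j(\mu,\nu)=L_j(a(\mu,\nu))$.

\begin{Lemma}\label{RelLemma}
The form $f_j$ factors through $S_j\otimes S_j$.
\end{Lemma}

\begin{proof}
By invariance under transposition, it suffices to consider the second argument. The image of~$\partial$ is annihilated because of~\eqref{AddEq}. For~$\partial'$, fix $\mu=x^s\theta_I$ and a monomial $x^t\theta_J$ with $|t|=b-1$ and $|J|=j+2$, and identify $J$ with $\{0,\dots,j+1\}$. For $q<q'$ in~$J$, put
$$l_{qq'}=\frac{\sum_{p\in I}\tau_p\,D_{s+e_p,\,t+e_q+e_{q'}}}{D_{s,\,t+e_q}\,D_{s,\,t+e_{q'}}}\;.$$
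The three term Pl\"ucker relation for flags gives $l_{qq'}+l_{q'q''}=l_{qq''}$. Hence $l_{qq'}=z_{q'}-z_q$ for suitable linear functions~$z_q$ of~$\tau$. Constant factors do not affect~$\omega$, so $f_j(\mu,\partial'(x^t\theta_J))$ is the integral over~$\Delta^j$ of
$$\sum_q(-1)^q\,\omega(z_{q'}-z_q:q'\ne q)
=\Bigl(\sum_q\prod_{q'\ne q}\frac1{z_{q'}-z_q}\Bigr)\ \iota\bigwedge_{q\ge1}d(z_q-z_0)\;,$$
where $\iota$ is contraction with the Euler field. The sum in brackets vanishes by Lagrange interpolation.
\end{proof}

Let $\partial_u$ denote $\partial$ followed by the projection onto multidegree~$u$. Since $\partial'$ preserves multidegrees, we have $\partial_u\partial=0$ and $\partial_u\partial'=-\partial'\partial_u$. So $\partial_u$ induces a map $S_j\to S_{j-1}$. Equations~\eqref{ODE} and~\eqref{Sylvester} give
\begin{equation}\label{BlockODE}
df_j=\sum_{|u|=|v|=b+j}f_{j-1}\circ(\partial_u\otimes\partial_v)\;d\log D_{u,v}\qquad\text{for }1\le j\le k\;.
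\end{equation}
The factor $D_{s,t}$ does not contribute, because $f_{j-1}(\partial\mu,\partial\nu)=0$.

\begin{Lemma}\label{KoszulLemma}
We have $S_0=\Z$, with every monomial representing~$1$. Let $j\ge1$.
\begin{enumerate}
\item The group $S_j$ is free, with basis the elements
$$x_*^{\,b-|s|}\prod_{p\ne*}(x_p-x_*)^{s_p}\;\theta_*\theta_I\;,$$
where $s\in\N^{V\setminus\{*\}}$, $|s|\le b$, $I\subset V\setminus\{*\}$, $|I|=j$, and $I$ contains the least element of the \emph{support} $I\cup\{p:s_p>0\}$.
\item The maps $\partial_{u_1}\cdots\partial_{u_j}\colon S_j\to S_0$ generate $\Hom(S_j,\Z)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $p\ne*$, put $y_p=x_p-x_*$ and $\eta_p=\theta_p-\theta_*$, and let $K=\Z[x_*,y]\otimes\Lambda[\eta]$. Then $Q=K\oplus\theta_*K$ and $\partial Q=K$. We have $\partial'\eta_p=y_p$, so $(K,\partial')$ is a Koszul complex, and $\phi\mapsto\theta_*\phi$ identifies $K/\partial'K$ with $Q/(\partial Q+\partial'Q)$. Split $K$ according to the multidegree in $y$ and~$\eta$. Multidegree zero gives $\Z[x_*]$, which accounts for~$S_0$. Every other multidegree gives, over $\Z[x_*]$, the augmented chain complex of the simplex spanned by its support. There the cokernel of the differential is freely generated by the faces containing the least vertex. This proves the claim on~$S_0$ and~(1). As these complexes are acyclic, it also shows that $\partial'\partial$ is injective on~$S_j$ for $j\ge1$, with coefficients in any field.

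We claim that $(\partial_u)_u\colon S_j\to\bigoplus_uS_{j-1}$ is injective with coefficients in any field. Let $\phi\in Q_j$ satisfy $\partial_u\phi=0$ in $S_{j-1}$ for all~$u$, and put $\psi_u=\partial'\partial_u\phi\in Q$. If $j=1$, then $\psi_u$ is $x^u$ times the class of $\partial_u\phi$ in~$S_0$, so $\psi_u=0$. If $j\ge2$, we use that $\partial\psi_u=0$. The summands $\partial\psi_u/\partial\theta_p$ have distinct multidegrees, so they all vanish. As $\psi_u$ has positive degree in~$\theta$, we get $\psi_u=0$ again. Summing over~$u$ gives $\partial'\partial\phi=0$, so $\phi=0$ in~$S_j$.

A map of finitely generated free abelian groups that is injective modulo every prime has a surjective dual. Hence (2) follows by induction.
\end{proof}

\begin{Definition}
Let $0\le j\le k$. A \emph{$j$-flattening} of a generic block matrix~$a$ is a tuple $(f_0,\dots,f_j)$ with $f_i\in\Hom(S_i\otimes S_i,\C)$, obtained by continuing the forms above along a path of generic block matrices from a totally positive matrix to~$a$. A $(k-1)$-flattening is simply called a \emph{flattening}.
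\end{Definition}

The $j$-flattened block matrices form a covering of the space of generic ones, and $j$-flattenings restrict to subsets of~$V$ that contain~$*$. For monomials $\mu,\nu\in Q_j$, a $(j-1)$-flattening of~$a$ induces a flattening of $a(\mu,\nu)$ in the sense of Definition~\ref{FlatDef}. The next result says that in each weight all branches occur, subject only to the linear relations of Lemma~\ref{RelLemma}.

\begin{Proposition}\label{FreeProp}
Let $1\le j\le k$, and let $(f_0,\dots,f_{j-1})$ be a $(j-1)$-flattening of~$a$. Then $\hat f_j(\mu,\nu)=\Lhat_j(a(\mu,\nu))$ defines a homomorphism $S_j\otimes S_j\to\C/\Z(j)$. A homomorphism $f_j\colon S_j\otimes S_j\to\C$ completes the tuple to a $j$-flattening if and only if it lifts~$\hat f_j$.
\end{Proposition}

\begin{proof}
A path that defines the given tuple also defines some~$f_j$, and any such~$f_j$ lifts $\hat f_j$ by Proposition~\ref{LhatProp}. It remains to show that monodromy can add any element of $\Hom(S_j\otimes S_j,\Z(j))$ to~$f_j$ without changing $f_0,\dots,f_{j-1}$.

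Solving the linear system~\eqref{BlockODE} along a loop gives a unipotent operator on the graded space $\bigoplus_{m=0}^j\Hom(S_m\otimes S_m,\C)$. For $1\le m\le j$, choose a minor $D_{u_m,v_m}$ of size $b+m$. Distinct minors are irreducible polynomials and not proportional. So there is a loop of generic matrices based at~$a$ along which this minor has winding number one, while all other minors of size at most~$n$ have winding number zero. Its operator is
$$M_m=1+2\pi i\,N_m+(\text{terms raising the degree by at least }2)\;,$$
where $N_m$ is composition with $\partial_{u_m}\otimes\partial_{v_m}$ in degree $m-1$, and zero in all other degrees. Since there is nothing above degree~$j$, the iterated group commutator is
$$[M_j,[\dots,[M_2,M_1]]]=1+(2\pi i)^j\,[N_j,[\dots,[N_2,N_1]]]=1+(2\pi i)^j\,N_j\cdots N_1\;.$$
The corresponding loop fixes $f_0,\dots,f_{j-1}$ and adds
$$(2\pi i)^j\,(\partial_{u_1}\cdots\partial_{u_j})\otimes(\partial_{v_1}\cdots\partial_{v_j})$$
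to~$f_j$. These elements generate $\Hom(S_j\otimes S_j,\Z(j))$ by Lemma~\ref{KoszulLemma}~(2).
\end{proof}

\begin{Corollary}\label{ExtendCor}
Let $a$ be generic, and let $\Sigma$ be a subcomplex of the simplex spanned by $V\setminus\{*\}$. Suppose that for the faces $\sigma$ of~$\Sigma$, we are given compatible $j$-flattenings of the restrictions of~$a$ to $\{*\}\cup\sigma$. Then they extend to a $j$-flattening of~$a$.
\end{Corollary}

\begin{proof}
Assume that $f_0,\dots,f_{j-1}$ have been constructed, and define $f_j$ on pairs of the basis elements of Lemma~\ref{KoszulLemma}~(1). If the union of the two supports is a face of~$\Sigma$, take the prescribed value, which lifts~$\hat f_j$. Otherwise take any lift.
\end{proof}

\begin{Remark}\label{PrincipalRem}
There is a canonical choice, which generalises the principal branch of the logarithm. For $j=1,2,\dots$ in turn, and on each pair of basis elements, take the lift with $-\frac12<\Re\bigl(f_j/(2\pi i)^j\bigr)\le\frac12$. This choice commutes with restriction to subsets of~$V$ containing~$*$.

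The case $n=k=j$, $|V|=k+1$ of Proposition~\ref{FreeProp} shows that the ambiguity of~$L_k$ on~$\Uhat_k$ is all of~$\Z(k)$.
\end{Remark}

\section{The Extended pre-Bloch Group of Weight $k$}\label{BlochSect}

Let $a$ be a flattened generic block matrix. Extend $(\mu,\nu)\mapsto a(\mu,\nu)\in\Uhat_k$ to a bilinear map $[\,\cdot\,,\cdot\,]\colon Q_k\times Q_k\to\Z[\Uhat_k]$.

\begin{Definition}
The \emph{extended pre-Bloch group} $\Phat_k(\C)$ of weight~$k$ is the quotient of $\Z[\Uhat_k]$ by the flattened singular matrices and by all elements $[\phi,\psi]$ such that $\phi$ or~$\psi$ vanishes in~$S_k$. Here $n\ge k$, $V$ and the flattened block matrix are arbitrary.
\end{Definition}

The relations of the second kind are generated by four families of $(k+2)$-term relations. They take over the role of the lifted five term relation in~\cite{N}, \cite{GZ}. By Propositions~\ref{LhatProp} and~\ref{FreeProp}, we have a homomorphism
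$$\Lhat_k\colon\Phat_k(\C)\longrightarrow\C/\Z(k)\;.$$

We now attach block matrices to simplices. Fix an $r\times r$-matrix~$Z$ whose minors are nonzero and whose leading principal minors are~$1$, for example the Pascal matrix $\bigl(\binom{i+j}i\bigr)_{0\le i,j\le b}$. A \emph{decoration} of a vertex is a quadruple $\xi=(A,B,C,C')$ of matrices of sizes $r\times n$, $n\times r$, $r\times r$ and $r\times r$. An $m$-simplex~$g$ of~$NG$ with decorations $\xi_0,\dots,\xi_m$ defines a block matrix on $V=\{*,0,\dots,m\}$ with blocks
\begin{equation}\label{BlockDef}
a_{pq}=A_p\,g_{pq}\,B_q\;,\qquad a_{*q}=C_q\;,\qquad a_{p*}=C'_p\;,\qquad a_{**}=Z\;.
\end{equation}
We call the decorated simplex generic if $a$ is generic. The rows and columns that do not belong to~$*$ are called \emph{inner}. An inner row carries a covector, namely a row of $A_pg_{p0}$, and an inner column carries a vector, namely a column of $g_{0q}B_q$. The inner entries of~$a$ are their pairings, so the inner submatrix has rank at most~$n$.

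\begin{Lemma}\label{GenericLemma}
Enlarge a generic decorated simplex, possibly empty, by one vertex, and extend~$g$ in any way. Then the decorations of the new vertex for which the result is generic form a nonempty Zariski open set.
\end{Lemma}

\begin{proof}
Openness is clear. The given inner submatrix is square and generic, so any $n$ or fewer of its vectors are linearly independent, and likewise for its covectors. Add the new rows one at a time. The parameters of a new row are its covector and its entries in the columns that are not inner. By linear independence, its entries in any $n$ or fewer columns can take arbitrary values. Expanding along the new row, we see that each new minor of size at most~$n$ is a nonzero linear function of the parameters. A general choice makes all these minors nonzero and keeps any $n$ or fewer covectors independent. Then add the new columns in the same way.
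\end{proof}

Let $\Xhat_m$ be the set of generic decorated $m$-simplices together with a flattening of~$a$. It is a covering of a Zariski open subset of the product of $G^m$ with an affine space. Thus $\Xhat_\bullet$ is a simplicial complex manifold with a forgetful map to~$NG$. For a complex manifold~$Y$ and $d\ge0$, let $Y\langle d\rangle$ be the set of germs of holomorphic maps $(\C^d,0)\to Y$. In particular, $Y\langle0\rangle=Y^\delta$.

\begin{Lemma}\label{ResLemma}
For every $d\ge0$, the map $\Xhat_\bullet\langle d\rangle\to NG\langle d\rangle$ induces an isomorphism on integral homology.
\end{Lemma}

\begin{proof}
Define $E_\bullet$ like $\Xhat_\bullet\langle d\rangle$, but with homogeneous coordinates $g_0,\dots,g_m\in G\langle d\rangle$, so that $g_{pq}=g_p^{-1}g_q$. The group $G\langle d\rangle$ acts freely on $E_\bullet$ with quotient $\Xhat_\bullet\langle d\rangle$. By the comparison theorem for free resolutions, it suffices to show that $E_\bullet$ is acyclic.

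Genericity of a germ is a condition at the origin, and a flattening at the origin extends uniquely to the germ. Let $\Sigma\subset E_\bullet$ be a finite subcomplex. By Lemma~\ref{GenericLemma}, there is a vertex with coordinate $1\in G$ and constant decoration whose join with each simplex of~$\Sigma$ is generic. Using Corollary~\ref{ExtendCor}, we flatten these joins compatibly, in order of increasing dimension. So the inclusion of~$\Sigma$ extends to the cone over~$\Sigma$.
\end{proof}

Let $h_b$ be the sum of all monomials of degree~$b$ in its arguments, with $h_{-1}=0$. We define cochains with values in~$S_k$ by
$$T(p_0,\dots,p_k)=h_b(x_{p_0},\dots,x_{p_k})\,\theta_{p_0}\cdots\theta_{p_k}\qquad\text{and}\qquad P(p_1,\dots,p_k)=T(*,p_1,\dots,p_k)\;.$$
For two such cochains, $[P\cup T]$ denotes the Alexander-Whitney product formed with the pairing $[\,\cdot\,,\cdot\,]$. It is a cochain on~$\Xhat_\bullet$ with values in $\Phat_k(\C)$, and the Leibniz rule holds. Put
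\begin{equation}\label{LambdaDef}
\lamhat=[P\cup T]=\bigl[\,T(*,0,\dots,k-1)\,,\;T(k-1,\dots,2k-1)\,\bigr]\;.
\end{equation}

\begin{Proposition}\label{CocycleProp}
We have $\delta T=0$, $\delta P=T$ and $\delta\lamhat=0$. Hence $\lamhat$ induces a homomorphism
$$\lamhat\colon H_{2k-1}(G^\delta)\cong H_{2k-1}(\Xhat_\bullet^\delta)\longrightarrow\Phat_k(\C)\;.$$
\end{Proposition}

\begin{proof}
Let $|I|=k+2$, and form $h_b$ and $h_{b-1}$ in the variables $x_p$ with $p\in I$. Omitting~$x_p$ from $h_b$ gives $h_b-x_ph_{b-1}$. Therefore
$$\delta T(I)=\partial(h_b\theta_I)-\partial'(h_{b-1}\theta_I)=0\in S_k\;.$$
For $*\in I$, this is the equation $\delta P=T$. It follows that $\delta\lamhat=[T\cup T]$. By~\eqref{Sylvester}, the determinant of each matrix in $[T\cup T]$ is a multiple of an inner minor of size $b+k+1=n+1$. So all these matrices are singular. The last claim uses Lemma~\ref{ResLemma} with $d=0$.
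\end{proof}

\section{The Cheeger-Chern-Simons Classes}\label{CCSSect}

Consider a flat bundle of rank~$n$ over a finite simplicial complex with ordered vertices. By Lemma~\ref{GenericLemma}, a general choice of decorations makes all simplices generic. Compatible flattenings are provided by Remark~\ref{PrincipalRem}. Any other compatible choices may be used in the following formula as well.

\begin{Theorem}[cf.~\cite{GZ}, Theorem~4.1]\label{MainThm}
Let $1\le k\le n$ and $\eps_k=-(-1)^{k(k-1)/2}$. Then
$$\chat_k=\eps_k\,\Lhat_k\circ\lamhat\colon H_{2k-1}(GL(n,\C^\delta))\longrightarrow\C/\Z(k)\;.$$
Explicitly, put $I=\{*,0,\dots,k-1\}$ and $J=\{k-1,\dots,2k-1\}$. Then $\chat_k$ is represented by the cocycle
$$\eps_k\sum_{\substack{s\in\N^I,\ t\in\N^J\\|s|=|t|=n-k}}\Lhat_k\Bigl(\bigl(D_{s+e_p,\,t+e_q}\bigr)_{p\in I,\,q\in J}\Bigr)\;.$$
\end{Theorem}

We first show that both sides extend holomorphically, and that it then suffices to compare them on finite subgroups. Let $\OO/\Z(k)$ be the sheaf of holomorphic functions with values in $\C/\Z(k)$. Group cohomology with such coefficients is studied in~\cite{Bry}; compare also~\cite{DHZ}.

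\begin{Lemma}\label{HoloLemma}
Both $\chat_k$ and $\Lhat_k\circ\lamhat$ lie in the image of the restriction map
$$H^{2k-1}(NG,\OO/\Z(k))\longrightarrow H^{2k-1}(G^\delta,\C/\Z(k))\;.$$
\end{Lemma}

\begin{proof}
We work with abelian sheaves on the site of complex manifolds and open covers. For a simplicial complex manifold~$Y_\bullet$, we have $H^*(Y_\bullet,\mathcal F)=\Ext^*(\Z[Y_\bullet],\mathcal F)$, where $\Z[Y_\bullet]$ is the complex of free abelian sheaves on the represented sheaves. Exactness can be tested on the stalks at the germs $(\C^d,0)$, and the stalk of $\Z[Y_\bullet]$ is the chain complex of $Y_\bullet\langle d\rangle$. So Lemma~\ref{ResLemma} gives an isomorphism
$$H^*(NG,\OO/\Z(k))\cong H^*(\Xhat_\bullet,\OO/\Z(k))\;.$$
It is compatible with restriction to the discrete topology, which is passage to the stalk with $d=0$. The holomorphic cocycle $\Lhat_k\circ\lamhat$ on $\Xhat_{2k-1}$ defines a class on the right. This proves the claim for $\Lhat_k\circ\lamhat$.

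Next, take $(2\pi i)^k$ times the Chern form of the canonical simplicial connection over~$NG$ and integrate it over the simplices~$\Delta^m$, see~\cite{Du2}. This gives a cocycle $\Phi\in\bigoplus_{m\le k}\Omega^{2k-m}(G^m)$ consisting of holomorphic forms of positive degree. Its periods lie in~$\Z(k)$. So $\Phi=\delta\chi$ in the total complex of smooth singular cochains on~$NG$ with values in $\C/\Z(k)$. The cochain $\chi$ represents the differential character of the connection, because $H_{2k-1}(BG)=0$, and hence its restriction to $NG^\delta$ represents~$\chat_k$.

Let $\mathcal S^\bullet$ be the sheafified complex of these cochains. Integration is a quasi-isomorphism $\Omega^\bullet/\Z(k)\to\mathcal S^\bullet$, since both complexes resolve the constant sheaf $\C/\Z(k)$. Therefore the cone of $\Omega^{\ge1}\to\mathcal S^\bullet$ is quasi-isomorphic to $\OO/\Z(k)$. The pair $(\Phi,\chi)$ defines a cocycle on~$NG$ with values in this cone, and it restricts to~$\chat_k$.
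\end{proof}

Embed $GL(k,\C)$ in~$G$ by $g'\mapsto\diag(g',1_b)$, and let $\pi_N\subset U(k)$ be the group of diagonal matrices of order dividing~$N$.

\begin{Lemma}\label{RigidLemma}
A class in $H^{2k}(BG,\Z(k))$ or in $H^{2k-1}(NG,\OO/\Z(k))$ that vanishes on $\pi_N$ for all~$N$ is zero.
\end{Lemma}

\begin{proof}
A class in $H^{2k}(BG,\Z)$ is a symmetric polynomial of degree~$k$ in the Chern roots. It is determined by its restriction to the first $k$ roots. By the K\"unneth formula, its restriction to~$\pi_N$ determines that polynomial modulo~$N$. This proves the first case.

The second case follows by naturality of the Bockstein, once we know that $H^m(NG,\OO)=0$ for $m>0$. Since $G$ is Stein, this group is computed by holomorphic $G$-invariant cochains $c(g_0,\dots,g_m)$. A cocycle~$c$ is the coboundary of $\int_{U(n)}c(u,g_1,\dots,g_m)\,du$. This function is holomorphic and $U(n)$-invariant, hence $G$-invariant.
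\end{proof}

\begin{Lemma}\label{StableLemma}
The restriction of $\lamhat$ to $H_{2k-1}(GL(k,\C^\delta))$ is the map $\lamhat$ for $n=k$.
\end{Lemma}

\begin{proof}
Let $Z_0$ be the leading $b\times b$-block of~$Z$. The $b\times n$-matrix $A_*=(0\ \ Z_0)$ and the $n\times b$-matrix $B_*=\binom0{1_b}$ are fixed by $GL(k,\C)$, and $A_*B_*=Z_0$. Given a cycle with structure group $GL(k,\C)$ on a finite simplicial complex, we choose decorations such that the first $b$ rows of~$C_q$ are $A_*B_q$ and the first $b$ columns of~$C'_p$ are $A_pB_*$. We may then count the first $b$ rows and columns belonging to~$*$ as inner. With this convention, the proof of Lemma~\ref{GenericLemma} applies unchanged, so generic decorations of this kind exist. Choose compatible flattenings.

Call an element of~$S_k$ inner if it is a combination of monomials whose multidegree at~$*$ is at most~$b$. The enlarged inner submatrix still has rank at most~$n$, so $[\phi,\psi]=0$ in $\Phat_k(\C)$ for inner $\phi$ and~$\psi$, by~\eqref{Sylvester}. Put
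$$P'(p_1,\dots,p_k)=x_*^b\,\theta_*\theta_{p_1}\cdots\theta_{p_k}\qquad\text{and}\qquad T'(p_0,\dots,p_k)=x_*^b\,\theta_{p_0}\cdots\theta_{p_k}\;.$$
Then $\delta P'=T'$, and the cochains $T$, $T'$ and $H=P-P'$ have inner values. Hence
$$[P\cup T]=[P'\cup T]=[P'\cup T']+[P'\cup\delta H]=[P'\cup T']\pm\delta[P'\cup H]\;.$$

The cochain $[P'\cup T']$ only involves the matrix $a'=(D_{be_*+e_p,\,be_*+e_q})_{p,q\in V}$. By~\eqref{Sylvester}, the map $a\mapsto a'$ sends generic block matrices to generic block matrices for $n=k$, and it preserves total positivity. So $a'$ inherits a flattening. Because $\det Z_0=1$ and $B_*Z_0^{-1}A_*=\diag(0,1_b)$, the Schur complement formula gives $a'_{pq}=A'_pg'_{pq}B'_q$ for $p,q\ne*$. Here $A'_p$ and $B'_q$ consist of the first $k$ entries of the first row of~$A_p$ and of the first column of~$B_q$. Moreover $a'_{**}=1$, and $a'_{*p}$ and $a'_{p*}$ depend only on~$\xi_p$. Thus $a'$ has the form~\eqref{BlockDef}, and $[P'\cup T']$ is the cocycle~\eqref{LambdaDef} for $n=k$.
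\end{proof}

\begin{Lemma}\label{UnitaryLemma}
For $n=k$, we have $\chat_k=\eps_k\,\Lhat_k\circ\lamhat$ on $H_{2k-1}(U(k)^\delta)$.
\end{Lemma}

\begin{proof}
Represent a homology class by a cycle~$\zeta$ on a finite simplicial complex of dimension $2k-1$ with a flat unitary bundle. Since $S^{2k-1}$ is $(2k-2)$-connected, the bundle has a section~$w$ of length one that is smooth on each simplex. Let $\vol$ be the invariant form of total mass one on~$S^{2k-1}$, oriented as the boundary of the ball. Flat trivialisations give a well-defined form $w^*\vol$, and we have the formula of Cheeger and Simons~\cite{CS} for the Euler character,
\begin{equation}\label{EulerEq}
\chat_k(\zeta)=-(2\pi i)^k\int_\zeta w^*\vol\;.
\end{equation}
Indeed, Chern's transgression form $\psi$ on the sphere bundle satisfies $d\psi=-c_k(\nabla)$ and equals $\vol$ for flat connections, and every odd dimensional cycle bounds in the universal sphere bundle $BU(k-1)$.

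By edgewise subdivision, we may assume that the mesh~$\epsilon$ is arbitrarily small and that there are $O(\epsilon^{1-2k})$ simplices. Decorate the vertex~$p$ by $B_p=w(p)$, $A_p=w(p)^*$ and $C_p=C'_p=1$. In a flat trivialisation over a simplex we then have $a_{pq}=w_p^*w_q$, and all entries of~$a$ are $1+O(\epsilon)$. Let $\beta=L_k(a_{IJ})\in\C$ be given by the integral~\eqref{LDef}, with $I$ and $J$ as in Theorem~\ref{MainThm}. This makes sense for every ordered $2k$-tuple of vertices of a simplex. By~\eqref{AddEq} and its transpose, $\delta\beta$ is the value of~$L_k$ at a singular positive matrix, which is zero by~\eqref{LDef}. So $\beta$ is a $\C$-valued cocycle on the ordered chain complex.

The decorations have arbitrarily small generic perturbations. For these, the integrals~\eqref{LDef} define compatible flattenings, since the generic positive matrices form a connected set that contains the totally positive ones. By continuity,
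$$(\Lhat_k\circ\lamhat)(\zeta)\equiv\beta(\zeta)\mod\Z(k)\;.$$

Subtracting the first column of $a_{IJ}$ from the others, we find
$$\det a_{IJ}=\overline{\det(w_0,\dots,w_{k-1})}\cdot\det(w_k-w_{k-1},\dots,w_{2k-1}-w_{k-1})=O(\epsilon^{2k-1})\;.$$
Put $dz=dz_1\wedge\dots\wedge dz_k$, and let $\eta$ be its contraction with the Euler field of~$\C^k$. By~\eqref{LDef},
$$\beta=\frac{\det a_{IJ}}{k!}+O(\epsilon^{2k})=(k-1)!\int_{[w_0,\dots,w_{k-1}]}\bar\eta\ \int_{[w_{k-1},\dots,w_{2k-1}]}dz+O(\epsilon^{2k})\;,$$
where the integrals are taken over affine simplices. Freezing the coefficients of~$\bar\eta$ on each simplex causes an error of the same order.

As $\beta$ is a $\C$-valued cocycle, alternation over the vertices does not change~$\beta(\zeta)$. For forms $\alpha$, $\alpha'$ with constant coefficients, the alternation of $\int\alpha\cup\int\alpha'$ on affine simplices is $\int\alpha\wedge\alpha'$. One sees this by first alternating over the permutations that fix the common vertex. Hence
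$$\beta(\zeta)=(k-1)!\int_\zeta w^*(\bar\eta\wedge dz)+O(\epsilon)\;.$$
The form $\bar\eta\wedge dz$ is $U(k)$-invariant, and
$$(k-1)!\int_{S^{2k-1}}\bar\eta\wedge dz=k!\int_{|z|\le1}d\bar z\wedge dz=(-1)^{k(k-1)/2}\,(2\pi i)^k\;.$$
Letting $\epsilon\to0$, we obtain $(\Lhat_k\circ\lamhat)(\zeta)=(-1)^{k(k-1)/2}(2\pi i)^k\int_\zeta w^*\vol$. Now compare with~\eqref{EulerEq}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainThm}]
By Lemma~\ref{HoloLemma}, the difference $\chat_k-\eps_k\,\Lhat_k\circ\lamhat$ comes from a class in $H^{2k-1}(NG,\OO/\Z(k))$. This class vanishes on every~$\pi_N$ by Lemmas~\ref{StableLemma} and~\ref{UnitaryLemma}. So it is zero by Lemma~\ref{RigidLemma}.
\end{proof}

\begin{Remark}
For $k=n=2$, Theorem~\ref{MainThm} and Remark~\ref{MPLRem} express $\chat_2$ by dilogarithms and logarithms. On $SL(2,\C)$ our cocycle differs from the one in~\cite{GZ} but gives the same class. For $k=3$, the functions in Remark~\ref{MPLRem} reduce to $\Li_3$, $\Li_2$ and logarithms. For $k\ge4$, the Aomoto polylogarithm does not reduce to classical polylogarithms, see~\cite{G2}, and we do not obtain a formula in terms of those alone. We also make no claim that $\lamhat$ is injective, so the isomorphism in~\cite[Corollary~4.2]{GZ} has no counterpart here.
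\end{Remark}

\section{A Local Formula for the Chern Classes}\label{ChernSect}

If we choose branches in weight~$k$ as well, the coboundary of our cocycle becomes a locally constant function with values in~$\Z(k)$. For $k=n=1$, it is the familiar cocycle $\log g_{01}+\log g_{12}-\log g_{02}$ for the first Chern class.

\begin{Corollary}\label{ChernCor}
Let $E$ be a complex vector bundle of rank $n\ge k$ over a finite polyhedron~$M$. There are an ordered open cover with contractible nonempty intersections, transition functions~$g_{pq}$ for~$E$, and constant decorations~$\xi_p$, such that the matrices~\eqref{BlockDef} are generic on all intersections. Any such data admit compatible continuous $k$-flattenings. For each choice of these,
$$(p_0,\dots,p_{2k})\longmapsto\frac{(-1)^{k(k-1)/2}}{(2\pi i)^k}\,f_k\bigl(T(p_0,\dots,p_k),\,T(p_k,\dots,p_{2k})\bigr)$$
is an integral \v Cech cocycle that represents $c_k(E)\in H^{2k}(M,\Z)$.
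\end{Corollary}

\begin{proof}
Fix a finite atlas for~$E$ with uniformly continuous unitary transition functions. Edgewise subdivision gives triangulations of arbitrarily small mesh in which each vertex has at most $N$ neighbours, for a fixed~$N$. We use the cover by open stars, each with a chart from the atlas. Colour the vertices with $N+1$ colours so that neighbours have different colours, and choose decorations in the unit ball, one colour at a time. Suppose that all minors of size at most~$n$ built from the vertices decorated so far have absolute value at least $c>0$. By Lemma~\ref{GenericLemma} and compactness, each vertex of the next colour can be decorated so that the new minors have absolute value at least $c'>0$ at the barycentres of the adjacent simplices, where $c'$ depends on~$c$ but not on the mesh. If the mesh is small, the bound $c'/2$ holds on the whole intersections. There are only $N+1$ steps, so one sufficiently small mesh works for all of them.

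We construct the flattenings by induction on the number of intersecting sets. Apply Corollary~\ref{ExtendCor} at one point of an intersection, and extend by lifting to the covering space. This yields a continuous map from the \v Cech nerve to~$\Xhat_\bullet$ that covers the classifying map to~$NG$.

By Theorem~\ref{MainThm} and Lemma~\ref{RigidLemma}, the class in $H^{2k-1}(NG,\OO/\Z(k))$ defined by $\Lhat_k\circ\lamhat$ has Bockstein $-\eps_k(2\pi i)^kc_k$. On the \v Cech nerve, the cocycle $\Lhat_k\circ\lamhat$ has the continuous $\C$-valued lift $f_k(P\cup T)$. So its Bockstein is represented there by $\delta f_k(P\cup T)=f_k(T\cup T)$.
\end{proof}

\end{document}
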